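\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{\roman{enumi})}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Hend}{H_{\mathrm{end}}}
\let\eps=\varepsilon
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{$L^p$ Hodge theory of QALE manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

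\begin{abstract}
On the QALE resolutions of $\C^n/G$ introduced by D.~Joyce, we prove the Hodge decomposition in $L^p$ for every $1<p<\infty$, and we identify the reduced $L^p$ cohomology with the image of compactly supported cohomology in ordinary cohomology. The singularities may have any depth. Our tool is a homotopy equivalence, bounded on all $L^p$ spaces, between the de Rham complex of the resolution and a sum of de Rham complexes of Euclidean spaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a complete Riemannian manifold, $\delta$ the formal adjoint of $d$, and $\cH^k(X)$ the space of $L^2$ harmonic $k$-forms. By orthogonal projection one obtains the decomposition
$$L^2(\Lambda^kT^*X)=\cH^k(X)\oplus\overline{dC_0^\infty}\oplus\overline{\delta C_0^\infty}.$$
It identifies $\cH^k(X)$ with the case $p=2$ of the reduced $L^p$ cohomology
$$\bH^k_p(X)=\{\alpha\in L^p(\Lambda^kT^*X),\ d\alpha=0\}\big/\,\overline{dC_0^\infty}^{\,L^p}.$$
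For $p\ne2$ the decomposition may fail and the cohomology may vary with $p$. Both phenomena occur on the connected sum of two Euclidean spaces (\cite{CCH,DK}). For every $p$, the natural topological candidate for $\bH_p^k(X)$ is
$$H^k_!(X):=\ima\big(H^k_c(X)\to H^k(X)\big).$$

We study the QALE (quasi-asymptotically locally Euclidean) manifolds of D.~Joyce \cite{J}. They are resolutions of $\C^n/G$, where $G\subset \mathrm U(n)$ is a finite group without nonzero invariant vectors. Among them are his Ricci-flat metrics on crepant resolutions. Our starting point is the following result.

\begin{theo}[G.~Carron \cite{C}]\label{carron}
Let $G\subset\mathrm{SU}(n)$ be such that $\mathbb S^{2n-1}/G$ has isolated singularities. For a QALE metric on a crepant resolution $X$ of $\C^n/G$, one has $\bH^k_2(X)\simeq H^k_!(X)$.
\end{theo}

C.~Kottke and F.~Rochon \cite{KR2} have since treated more general metrics of depth two, as well as the Hilbert schemes of points of $\C^2$. P.~Dimakis and F.~Rochon \cite{DR} have treated generic quiver varieties. These Hodge theorems concern $p=2$. They rest on the calculus of \cite{KR1}, which also describes the resolvent at low energy, under conditions on the dimensions of the strata that fail when the fixed space of an element of $G$ is a line.

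For $p\neq2$, the closest results concern manifolds whose cone at infinity has a smooth cross-section. C.~Guillarmou and D.~Sher \cite{GS} study the Riesz transform on forms of asymptotically conic manifolds. On ALE manifolds, K.~Kr\"oncke and O.~Petersen \cite{KP} estimate heat flows, and B.~Devyver and K.~Kr\"oncke \cite{DK} determine the $L^p$ cohomology and the range of validity of the Hodge decomposition. On a QALE manifold, however, the curvature need not tend to zero at infinity.

Our main result extends Theorem~\ref{carron} to the whole range of $p$. It makes no assumption on the singularities, and the resolution need not be crepant. We write $D=d+\delta$ and $\Delta=D^2$, and $\Pi$ is the orthogonal projector onto $\cH(X)$.

\begin{theo}\label{main}
Let $X$ be a QALE manifold asymptotic to $\C^n/G$. For every degree $k$ and every $1<p<\infty$:
\begin{enumerate}
\item the natural map to de Rham cohomology is an isomorphism $\bH^k_p(X)\simeq H^k_!(X)$;
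\item $\{\alpha\in L^p(\Lambda^kT^*X),\ \Delta\alpha=0\}=\cH^k(X)$;
\item the Riesz transform $D\Delta^{-1/2}(1-\Pi)$ is bounded on $L^p$, and there is a topological direct sum
$$L^p(\Lambda^kT^*X)=\cH^k(X)\oplus\overline{dC_0^\infty}^{\,L^p}\oplus\overline{\delta C_0^\infty}^{\,L^p}.$$
\end{enumerate}
\end{theo}

The range of $p$ is optimal, and the theorem can be destroyed by a surgery in a compact part of $X$ (see \S\ref{limits}).

To explain why it holds, let $V_i$, $i\in I$, be the fixed spaces of the subgroups of $G$, from $V_0=\C^n$ to $V_\infty=\{0\}$. Far out along $V_i$, the manifold $X$ is modelled on $V_i\times Y_i$, where $Y_i$ is again QALE. Here $Y_0$ is a point and $Y_\infty=X$. Consider the Euclidean complex
$$\cM=\Big(\bigoplus_{i\in I}\Omega(V_i)\otimes H_!(Y_i)\Big)^G,$$
graded by total degree, and let $D_0$ be its operator $d+\delta$.

\begin{theo}\label{equiv}
The de Rham complex of $X$ is homotopy equivalent to $\cM$. The maps and the homotopies have finite propagation and are bounded on $L^p$ for all $1\le p\le\infty$.
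\end{theo}

This is a metric counterpart of the decomposition theorem of \cite{BBD}. The map is built from correspondences, as in the work of M.~de Cataldo and L.~Migliorini \cite{dCM}, although neither result is used in the proof. Theorem~\ref{equiv} gives part i) of Theorem~\ref{main}. It also computes the cohomology for all weights $(1+|x|)^a$ (Theorem~\ref{weights}); the case $p=2$, $|a|>2n$, in depth two, is stated at the end of \cite{C}.

For parts ii) and iii) we show that $\cM$ is also the limit of $X$ at low energy. The identification operator $J$ below transplants to $X$ the products $\beta\wedge h$, where $\beta\in\Omega(V_i)$ and $h\in\cH(Y_i)$.

\begin{theo}\label{resolvent}
Let $1<p<\infty$ and $\eps>0$. Then $\cH(X)\subset L^p$, the operator $J$ is bounded on $L^p$, and there are $C,s>0$ such that, for $0<|z|\le1$ and $|\ima z|\ge\eps|z|$,
$$\big\|(z-D)^{-1}-J(z-D_0)^{-1}J^*\big\|_{L^p\to L^p}\le C|z|^{s-1}.$$
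\end{theo}

The idea of deducing $L^p$ bounds for singular integrals from convergence to a constant coefficient model comes from homogenization theory (M.~Avellaneda and F.-H.~Lin \cite{AL}). We also obtain the exact rate at which the heat flow converges to the harmonic projector.

\begin{theo}\label{heat}
Let $\nu_k$ be the smallest real dimension of a space $V_i\ne\{0\}$ such that $\Omega(V_i)\otimes H_!(Y_i)$ is nonzero in degree $k$. For $1<p\le q<\infty$ and $t\ge1$, we have on $k$-forms
$$\|e^{-t\Delta}-\Pi\|_{L^p\to L^q}\asymp t^{-\frac{\nu_k}{2}\left(\frac1p-\frac1q\right)}.$$
\end{theo}

For example, on a crepant resolution of $\C^3/G$ with non-isolated singularities, $\nu_k=2$ for $k=2,3,4$. In these degrees heat decays as it does in the plane.

The paper is organized as follows. Section 2 collects definitions and standard estimates. In Section 3 we give a criterion for passing from local to global homotopy equivalences. Section 4 deals with Euclidean space, and Section 5 with the geometry of QALE manifolds. Theorem~\ref{equiv} is proved in Section 6 and the remaining theorems in Section 7.

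\section{$L^p$ cohomology (with weights)}

Let $M$ be a complete Riemannian manifold with finitely many components, and let $\mu$ be a positive continuous weight. We put $L^p_\mu=L^p(\mu\,d\vol)$ and define $\bH^k_{p,\mu}(M)$ as in the introduction. By completeness, $C_0^\infty$ is dense in $\{\alpha\in L^p_\mu,\ d\alpha\in L^p_\mu\}$ for $p<\infty$. This justifies our integrations by parts. We write $\|\cdot\|_p$ both for the $L^p$ norm and for the norm of operators on $L^p$. The bracket $[d,T]$ is the graded commutator.

We assume from now on:
\begin{equation}\label{HH}
\begin{gathered}
\text{the injectivity radius is positive, the curvature and all its derivatives}\\
\text{are bounded, and }\vol B(x,r)\le C(1+r)^N\text{ for some }C,N.
\end{gathered}
\end{equation}
The following facts are then known.
\begin{itemize}
\item[(a)] If $\supp\hat\varphi\subset[-r,r]$, then $\varphi(D)$ enlarges supports by at most $r$. If $\varphi$ is a Schwartz function and $1\le p\le q\le\infty$, the norm of $\varphi(D):L^p\to L^q$ is bounded by a fixed Schwartz seminorm of $\varphi$ (\cite{CGT}).
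\item[(b)] $\|e^{-t\Delta}\|_p+\sqrt t\,\|De^{-t\Delta}\|_p\le C$ for $0<t\le1$ and $1\le p\le\infty$ (see for instance \cite{TW}).
\item[(c)] For $1<p<\infty$ and $b\geq1$ large, $D(b^2+\Delta)^{-1/2}$ is bounded on $L^p$ (\cite{B}).
\end{itemize}
By separating degrees, a bound on $D\varphi(\Delta)$ gives bounds on $d\varphi(\Delta)$ and $\delta\varphi(\Delta)$.

Fix a real even function $f$ with $f(0)=1$ and $\hat f\in C_0^\infty$, and put $f_1(x)=(1-f(x))/x$. Let $R=f(D)$, and let $\Theta$ be the component of degree $-1$ of $f_1(D)$.

\begin{lem}\label{crude}
Let $1\le p\le\infty$.
\begin{enumerate}
\item $R$ and $\Theta$ have finite propagation, preserve smooth forms and are bounded on $L^p$. Moreover $R$ takes values in smooth forms, it is bounded from $L^1$ to $L^\infty$, and $1-R=[d,\Theta]$.
\item On $\cS=\{0<|z|\le1,\ |\ima z|\ge\eps|z|\}$ we have $\|(z-D)^{-1}\|_p\le C|z|^{-m}$ for some $m$. For $y\ge1$ we have $\|D(y^2+\Delta)^{-1}\|_p\le C$.
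\end{enumerate}
\end{lem}

\begin{proof}
The Fourier transform of $f_1$ has compact support, and $f_1(x)-\int_0^1xe^{-tx^2}dt$ is a Schwartz function. So i) follows from (a) and (b). For ii), apply (a) and (b) to
$$(\Delta-z^2)^{-1}=\int_0^1e^{-t(\Delta-z^2)}dt+e^{-(\Delta-z^2)}(\Delta-z^2)^{-1}$$
and to its product with $D$.
\end{proof}

\section{Controlled homotopies and the passage from local to global}

\subsection{Definitions}
Let $V=\C^n$. A \emph{manifold over} $V/G$ is a manifold $M$ satisfying \eqref{HH}, together with a proper continuous map $\pi:M\to V/G$. We require that images of unit balls have bounded diameter, and that preimages of unit balls are covered by a bounded number of unit balls. We write $|x|$ for $|\pi(x)|$.

A \emph{complex over} $V/G$ is the de Rham complex of such a manifold. We allow coefficients in a finite dimensional graded Euclidean space on each component. We also allow restriction to the invariants of a finite group of isometries preserving $\pi$.

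Put $\cD=\{\alpha\in L^1_\loc,\ d\alpha\in L^1_\loc\}$, and let $\cD_c$ be the subcomplex of forms with compact support. By Lemma~\ref{crude}, these compute $H$ and $H_c$. We denote by $\Hend$ the cohomology of $\cD/\cD_c$, so that
\begin{equation}\label{les}
\cdots\to H^k_c\to H^k\to \Hend^k\to H^{k+1}_c\to\cdots
\end{equation}
is exact.

\begin{defi}
An operator $T$ between the $L^1_\loc$ spaces of two such complexes is \emph{controlled} if it is bounded on $L^1$ and on $L^\infty$, and if $\pi(\supp T\alpha)$ lies within a fixed distance of $\pi(\supp\alpha)$. A controlled operator is
\begin{itemize}
\item \emph{smoothing} if it is bounded from $L^1$ to $L^\infty$;
\item \emph{admissible} if it preserves $\cD$ and $[d,T]$ agrees on $\cD$ with a controlled operator;
\item a \emph{morphism} if it is admissible of degree $0$ and $[d,T]=0$.
\end{itemize}
Two morphisms are \emph{homotopic} if they differ by $[d,K]$ with $K$ admissible. An \emph{equivalence} is a morphism that is invertible up to homotopy.
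\end{defi}

By interpolation and finite propagation, a controlled operator is bounded on $L^p_\mu$ for every $p$ and every $\mu=(1+|x|)^a$. An equivalence therefore induces isomorphisms on all the spaces $\bH_{p,\mu}$.

If $T$ is admissible, so is the operator $1\otimes T$ on the product with a Euclidean space, and $[d,1\otimes T]=1\otimes[d,T]$ with the usual sign rule. It suffices to check this on sums of products of smooth forms, which are dense in $\cD$.

Let $\Gamma\subset V/G$ be a closed cone. By \emph{near} $\Gamma$ we mean over a set $\{|x|>r,\ \dist(x,\Gamma)<\eta|x|\}$, for some $r,\eta>0$. Two controlled operators have the same \emph{germ} along $\Gamma$ if they agree on the forms supported near $\Gamma$. Germs can be composed, because of finite propagation. Mollifying indicator functions at scale one gives cutoff functions with bounded gradient, and multiplication by these is admissible. Hence the admissible germs along $\Gamma$ depend only on the parts of the complexes near $\Gamma$, up to bi-Lipschitz diffeomorphism over $V/G$.

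\subsection{The criterion}

\begin{prop}\label{glue}
Let $\Phi$ be a smoothing morphism. Suppose that $V/G$ is covered by closed cones $\Gamma_1,\dots,\Gamma_l$ along each of which the germ of $\Phi$ is an equivalence. Then:
\begin{enumerate}
\item $\Phi$ induces an isomorphism on $\Hend$;
\item the map induced on $H$ has finite dimensional kernel and cokernel;
\item if this last map is an isomorphism, then $\Phi$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
We work on the mapping cone, with differential $d(\beta,\alpha)=(d\beta+\Phi\alpha,-d\alpha)$. By the usual algebraic identities, $\Phi$ is an equivalence if and only if the identity of the cone is homotopic to zero. The same holds for germs.

There are thus admissible operators $K_j$ such that $E_j=1-[d,K_j]$ has zero germ along $\Gamma_j$. The product $E_1\cdots E_l$ has zero germ along every $\Gamma_j$, so it kills all forms supported outside some compact set. The morphism
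$$E_0=1-[d,\Theta\oplus(-\Theta)]:\ (\beta,\alpha)\mapsto\big(R\beta+(\Phi\Theta-\Theta\Phi)\alpha,\ R\alpha\big)$$
is smoothing. Hence $E=E_1\cdots E_lE_0$ has a bounded kernel with compact support, and $1-E=[d,K]$ with $K$ admissible. Since $E\cD\subset\cD_c$, the cone has $\Hend=0$. This proves i).

The operator $E$ is compact on $L^2$. As it commutes with $d$, it is also compact on the Hilbert space $\{\alpha\in L^2,\ d\alpha\in L^2\}$, and its resolvents commute with $d$. Let $P$ be its Riesz projector for the eigenvalue $1$. Let $u(\zeta)$ be equal to $0$ near $1$ and to $(1-\zeta)^{-1}$ near the rest of the spectrum. Both $P$ and $u(E)-1-E$ have the form $Ev(E)E$, with $v$ holomorphic near the spectrum. So $P$ and $u(E)$ are morphisms, and
$$1-P=(1-E)u(E)=[d,Ku(E)].$$
The cohomology of the cone is therefore that of the finite dimensional complex $\ima P$, which proves ii). If it vanishes, choose a contraction $\kappa$ of $\ima P$. Then $\kappa P$ is admissible and $P=[d,\kappa P]$, which proves iii).
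\end{proof}

\section{$L^p$ cohomology of Euclidean space}

In this section we work on $\R^\nu$, with $\nu\ge2$.

\subsection{Weighted cohomology}
The following computation uses the dilation argument applied to cones in \cite{C}.

\begin{prop}\label{euclid}
Let $1<p<\infty$ and $\mu=(1+|v|)^a$. Then $\bH^0_{p,\mu}(\R^\nu)=\R$ if $a<-\nu$, and $\bH^\nu_{p,\mu}(\R^\nu)=H^\nu_c(\R^\nu)$ if $a>(p-1)\nu$. In all other cases $\bH^k_{p,\mu}(\R^\nu)=0$. Moreover $\bH^k_1(\R^\nu)=H^k_c(\R^\nu)$.
\end{prop}

\begin{proof}
Degree $0$ is clear. Let $\alpha\in L^p_\mu$ be closed of degree $k\ge1$. After applying $R$ and subtracting an element of $dC_0^\infty$, we may assume that $\alpha$ is smooth and vanishes on the unit ball. Let $m_t$ be the dilation by $t$, let $\xi$ be the Euler field, and put $\kappa=\nu+a-kp$. Then
$$\|m_t^*\alpha\|^p_{L^p_\mu(|v|>1)}\le Ct^{-\kappa},\qquad \alpha-m_t^*\alpha=d\beta_t,\qquad\beta_t=\int_t^1\xi\lrcorner\, m_r^*\alpha\,\frac{dr}r .$$
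If $\beta/(1+|v|)$ and $d\beta$ belong to $L^p_\mu$, then $d\beta$ is zero in reduced cohomology, as one sees by cutting off $\beta$ on large dyadic annuli. This applies to $\beta_t$.

If $\kappa\le0$, then $m_t^*\alpha$ tends weakly to $0$ as $t\to0$, so the class of $\alpha$ is zero. If $\kappa>0$, then $\beta_t/|v|$ converges in $L^p_\mu(|v|>1)$ as $t\to\infty$. So the class of $\alpha$ has a compactly supported representative, and it vanishes if $k<\nu$. For $k=\nu$, the condition $\kappa>0$ reads $a>(p-1)\nu$, and it makes $\alpha\mapsto\int\alpha$ continuous on $L^p_\mu$.

For $p=1$ and $a=0$, the case $\kappa>0$ covers the degrees $1\le k<\nu$. In degree $\nu$, the space $dC_0^\infty$ is dense among the integrable forms of integral zero.
\end{proof}

\subsection{Smoothing at scale $T$}
For $T\ge1$, put $S_T=f(TD)$ and let $\Theta_T$ be the component of degree $-1$ of $Tf_1(TD)$. Then
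\begin{equation}\label{ST}
1-S_T=[d,\Theta_T]=Tf_1(TD)D.
\end{equation}

\begin{lem}\label{scale}
Let $1\le p\le q\le\infty$ and $\gamma=1/p-1/q$.
\begin{enumerate}
\item $\|f_1(TD)\|_p\le C$ and $\|(1-R)S_T\|_p\le C/T$.
\item $\|S_T\|_{L^p\to L^q}\le CT^{-\nu\gamma}$. If $\nu\gamma<1$, then $\|\Theta_T\|_{L^p\to L^q}\le CT^{1-\nu\gamma}$.
\item If $O$ lies between two parallel real hyperplanes at distance $\rho$, then $\|\mathbf 1_OS_T\|_p\le C(\rho/T)^{1/p}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part i) follows by scaling, since $(1-R)S_T=f_1(D)Df(TD)$. The operators $S_T$ and $\Theta_T$ are convolutions by $T^{-\nu}u(v/T)$ and $T^{1-\nu}\theta(v/T)$, where $u\in C_0^\infty$ and $\theta=O(|v|^{1-\nu})$ has compact support. Young's inequality gives ii). Part iii) is immediate for $p=1$ and $p=\infty$, and follows in general by interpolation.
\end{proof}

\section{The geometry of QALE manifolds}

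\subsection{Definition}
Let $A_i$ be the pointwise stabilizer of $V_i$ in $G$ and $G_i$ its setwise stabilizer. Put $B_i=G_i/A_i$ and $W_i=V_i^\perp$. We write $j\le i$ when $V_j\supset V_i$. The function
$$\sigma_i=\dist\Big(\,\cdot\,,\bigcup_{j\not\le i}V_j\Big)$$
is $G_i$-invariant, and $\sigma_\infty=+\infty$. A \emph{resolution} of $V/G$ is a proper modification $\pi:X\to V/G$ by a connected complex manifold. The next definition is by induction on $n$.

\begin{defi}\label{qale}
A resolution $X$ with a complete metric $g$ of bounded geometry is a \emph{QALE manifold asymptotic to} $V/G$ if there are $r_0,\tau>0$ and, for each $i\ne\infty$, a QALE manifold $Y_i$ asymptotic to $W_i/A_i$, such that the following holds for the Riemannian products $X_i=V_i\times Y_i$.
\begin{enumerate}
\item There is a local biholomorphism $\psi_i$ from $\{\sigma_i>r_0\}\subset X_i$ to $X$ which lies over $V/A_i\to V/G$ and is bijective on the fibres of the resolutions.
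\item $|\psi_i^*g-g_{X_i}|\le \min(\frac12,C\sigma_i^{-\tau})$.
\item The action of $G$ on $\bigsqcup W_i/A_i$ lifts to an action on $\bigsqcup Y_i$ by holomorphic isometries, and the manifolds attached to $Y_i$ by this definition are the $Y_j$, $j<i$.
\end{enumerate}
We put $X_\infty=Y_\infty=X$.
\end{defi}

Joyce's QALE K\"ahler metrics on local product resolutions have these properties, with $\tau=2$ (\cite[\S\S1--2]{J}). Their bounded geometry follows by induction from the estimates on derivatives in his definition. Every crepant resolution is a local product resolution (\cite[\S3]{J}). We shall not use the K\"ahler condition.

\subsection{The charts at infinity}\label{charts}
The open cone $C_i=\{\dist(\cdot,V_i)<\sigma_i\}$ contains every vector whose stabilizer is $A_i$. Hence the $C_i$, $i\ne\infty$, cover $V\setminus\{0\}$. If $V_i\ne V_j$ have the same dimension, then $\sigma_i\le\dist(\cdot,V_j)$ and $\sigma_j\le\dist(\cdot,V_i)$, so $C_i\cap C_j=\emptyset$. Therefore $C_i/G_i$ is an open cone of $V/G$.

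Choose closed cones $\Gamma_i\subset C_i/G_i\cup\{0\}$, $i\ne\infty$, which cover $V/G$. Near $\Gamma_i$ we have $\sigma_i\ge c|x|$. There $B_i$ acts freely on $X_i$, and $\psi_i$ is a bi-Lipschitz identification of $X_i/B_i$ with $X$. It follows by induction on $n$ that $X$ is a manifold over $V/G$ in the sense of Section 3.

\section{$L^p$ cohomology of QALE manifolds}

\subsection{The comparison map}
We prove Theorem~\ref{equiv} by induction on $n$, together with the finiteness of $\dim H(X)$. The case $n=0$ is trivial.

Choose graded spaces $\cZ_i$ of smooth closed compactly supported forms on $Y_i$ which map isomorphically onto $H_!(Y_i)$. By averaging we choose them $G$-equivariantly. The induction hypothesis applies to any such choice. We write
$$\cM=\cM'\oplus\cZ_\infty,\qquad\cM'=\Big(\bigoplus_{i\ne\infty}\Omega(V_i)\otimes\cZ_i\Big)^G.$$
The summand $\cZ_\infty$ sits over the origin. We shall see that it has finite dimension.

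Let $V^\circ\subset V$ be the dense Zariski open set on which $G$ acts freely and over which all the resolutions $X_i\to V/A_i$ are isomorphisms. A form on $X_i$ pulls back to $V^\circ$. For a $G$-invariant family $\eta=(\eta_i)$ of forms on the $X_i$, the sum of these pullbacks is $G$-invariant. It thus defines a form $\Sigma\eta$ almost everywhere on $X$. If each $\eta_i$ is supported in $\{\sigma_i>r_0\}$, then
\begin{equation}\label{push}
\Sigma\eta=\sum_i\frac{|A_i|}{|G|}\,\psi_{i*}\eta_i .
\end{equation}
Define $\iota_0(\beta\otimes c)=\beta\wedge c\in\Omega(X_i)$ for $\beta\in\Omega(V_i)$ and $c\in\cZ_i$. Put $\Phi^\flat=\Sigma\iota_0$, without any cutoff.

The $j$-th component of $\iota_0\omega$ is supported within bounded distance of $V_j$. So in the chart near $\Gamma_i$, only the indices $j\le i$ contribute, and for these $V_j=V_i\times(V_j\cap W_i)$. Near $\Gamma_i$, the complex $\cM$ is therefore the $B_i$-invariant part of the product of $\Omega(V_i)$ with the complex $\cM$ of $Y_i$, and
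\begin{equation}\label{local}
\Phi^\flat=1\otimes\Phi^\flat_{Y_i}\quad\text{near }\Gamma_i.
\end{equation}

\begin{lem}\label{lelong}
For smooth $\omega\in\cM$, the form $\Phi^\flat\omega$ is locally integrable on $X$, and $d\Phi^\flat\omega=\Phi^\flat d\omega$. For $\omega\in\cM'$ we have, uniformly in $x\in V/G$,
$$\int_{\pi^{-1}B(x,1)}|\Phi^\flat\omega|\le C\sup_{\pi^{-1}B(x,C)}|\omega|.$$
\end{lem}

\begin{proof}
Let $Z_i$ be the closure of the image of $V^\circ$ in $X_i\times X$. It is an irreducible component of $X_i\times_{V/G}X$, hence an analytic set of dimension $n$, proper over $X$. For a test form $\varphi$ on $X$,
$$\int_X\Phi^\flat\omega\wedge\varphi=\sum_i\frac{|A_i|}{|G|}\int_{Z_i}\mathrm{pr}_1^*(\iota_0\omega_i)\wedge\mathrm{pr}_2^*\varphi .$$
By Lelong's theorem \cite{L}, an analytic set has locally finite volume and its current of integration is closed. This gives the first two assertions, and the estimate for $x$ in a compact set. Near each $\Gamma_i$, the estimate follows from \eqref{local}, Fubini's theorem and the same estimate on $Y_i$.
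\end{proof}

We set $\Phi=R\Phi^\flat R$. By Lemmas~\ref{crude} and~\ref{lelong}, its restriction $\Phi'$ to $\cM'$ is a smoothing morphism. For $c\in\cZ_\infty$ we have $\Phi c=Rc=c-d\Theta c$.

\subsection{Proof of Theorem~\ref{equiv}}
We show that $\Phi$ is an equivalence.

\emph{The germs.} By induction, $1\otimes\Phi_{Y_i}$ is an equivalence. It is $B_i$-equivariant. Averaging an inverse and the homotopies shows that it is an equivalence on invariant forms. Put $R_1=1\otimes R$ and $\Theta_1=1\otimes\Theta$, on the source and on the target. Then $1\otimes\Phi_{Y_i}=R_1\Phi^\flat R_1$ on smooth forms near $\Gamma_i$, and we have the identity of germs
$$\Phi'-R(1\otimes\Phi_{Y_i})R=\big[d,\ R(\Theta_1\Phi^\flat+R_1\Phi^\flat\Theta_1)R\big].$$
The operator inside the bracket is controlled. Indeed the right-hand $R$ maps $L^1$ to smooth bounded forms, the middle factor maps these to uniformly locally integrable forms by Lemma~\ref{lelong}, and the left-hand $R$ maps those to bounded forms. All three have finite propagation. As $R$ is homotopic to $1$, the germ of $\Phi'$ along $\Gamma_i$ is an equivalence.

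\emph{The cohomology.} By Proposition~\ref{glue}, $\Hend(\cM')\simeq\Hend(X)$, and $H(X)$ has finite dimension. In particular so does $\cZ_\infty$.

For $i\ne\infty$, the space $V_i$ has positive dimension and $G_i$ preserves its orientation. Hence $H_c(\cM')$ and $H(\cM')$ have the same total dimension $b$, and the map between them is zero. By \eqref{les}, $H(\cM')$ injects into $\Hend(\cM')$, which has dimension $2b$.

On $X$, Poincar\'e duality gives $\dim H_c(X)=\dim H(X)$. So \eqref{les} shows that $H(X)/H_!(X)$ is a subspace of $\Hend(X)$ of half the dimension, that is, of dimension $b$. The map
$$\Phi':H(\cM')\to H(X)/H_!(X)\subset\Hend(X)$$
is injective, hence bijective. Since $\Phi$ maps $\cZ_\infty$ isomorphically onto $H_!(X)$, it induces an isomorphism $H(\cM)\simeq H(X)$. Proposition~\ref{glue}~iii) concludes the proof.\qed

\subsection{Weighted $L^p$ cohomology}
Theorem~\ref{equiv} and Proposition~\ref{euclid} give the following at once.

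\begin{thm}\label{weights}
Let $1<p<\infty$, $a\in\R$, $\mu=(1+|x|)^a$ and $d_i=\dim_\R V_i$. Then
$$\bH^k_{p,\mu}(X)\simeq H^k_!(X)\ \oplus\bigoplus_{i,\ a<-d_i}H^k_!(Y_i)^{B_i}\ \oplus\bigoplus_{i,\ a>(p-1)d_i}H^{k-d_i}_!(Y_i)^{B_i},$$
where $i$ runs over representatives of the $G$-orbits in $I\setminus\{\infty\}$. Moreover $\bH^k_1(X)\simeq H^k_c(X)$.
\end{thm}

For $a=0$, the isomorphism is induced by the inclusion of $\cZ_\infty$ in the closed $L^p$ forms. This proves Theorem~\ref{main}~i). These results remain true for any metric bi-Lipschitz to $g$.

\section{$L^p$ harmonic forms on QALE manifolds}

We prove Theorem~\ref{resolvent} by induction on $n$. It is trivial for $n=0$, and we assume it for the $Y_i$, $i\ne\infty$.

\subsection{The operator $J$}
By Theorem~\ref{main}~i) with $p=2$, the map $c\mapsto\Pi c$ is an isomorphism $\cZ_i\simeq\cH(Y_i)$ for every $i$. Put $\iota(\beta\otimes c)=\beta\wedge\Pi c$, and give $X_i$ the measure $|A_i||G|^{-1}d\vol$. We transport the scalar product and the Hodge star of $\bigsqcup X_i$ to $\cM$ by $\iota$. Then $\delta=-*d*$ on $\cM$, as on $X$.

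Choose an invariant family $\chi=(\chi_i)$ of cutoff functions on the $X_i$, with bounded gradient, supported in $\{\sigma_i>r_0\}$ and equal to $1$ on $\{\sigma_i>r_1\}$ for some $r_1$. We define
$$J=\Sigma\chi\iota,\qquad J'=J|_{\cM'}.$$
By \eqref{push} and the induction hypothesis, $J'$ is bounded on $L^p$ for $1<p<\infty$. On $\cZ_\infty$, the operator $J$ is an isometry onto $\cH(X)$. Hence
\begin{equation}\label{split}
J\varphi(D_0)J^*=J'\varphi(D_0)J'^*+\varphi(0)\Pi .
\end{equation}

\begin{lem}\label{fibre}
Let $i\ne\infty$, $c\in\cZ_i$ and $1<p<\infty$. For $L\ge1$, put $\lambda_L(c)=-L^2\delta(1+L^2\Delta)^{-1}c$ on $Y_i$. Then, for some $s>0$,
$$\|\lambda_L(c)\|_p\le CL,\qquad\|c+d\lambda_L(c)-\Pi c\|_p\le CL^{-s},\qquad\|\Pi c\|_{L^p(|y|>L)}\le CL^{-s}.$$
\end{lem}

\begin{proof}
Apply Theorem~\ref{resolvent} on $Y_i$ at $z=\pm\sqrt{-1}/L$. This gives the first bound. With the operators $J'$ and $D_0$ of $Y_i$, it also gives
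$$c+d\lambda_L(c)=(1+L^2\Delta)^{-1}c=\Pi c+J'(1+L^2D_0^2)^{-1}J'^*c+O(L^{-s}).$$
The form $J'^*c$ lies in every $L^q$, $1<q<\infty$. Young's inequality, with $q$ slightly smaller than $p$, shows that the middle term is $O(L^{-s})$ in $L^p$.

Since $|f(x)|\le C(1+x^2)^{-1}$, the spectral theorem now gives $\|f(LD)c-\Pi c\|_2\le CL^{-s}$. The form $f(LD)c$ is supported in $\{|y|\le CL\}$. This proves the last bound for $p=2$. The general case follows from H\"older's inequality, as $\Pi c$ lies in every $L^q$, $1<q<\infty$.
\end{proof}

Fix $p_1\in(1,2)$. For families of operators depending on $T\ge1$, we write $A\approx B$ if there are $C,s>0$ such that
$$\|A-B\|_p\le CT^{-s}\quad\text{for all }p\in[p_1,p_1'].$$
This relation is stable under adjoints. The operators $S_T$ and $\Theta_T$ act on $\cM'$.

For fixed $y\in Y_i$, the set $\{v\in V_i,\ \sigma_i(v,y)\le\rho\}$ is contained in at most $|I|$ slabs of width $C\rho$. Indeed, for each $j\not\le i$ there is a real linear form which vanishes on $V_j$ but not on $V_i$. By Lemma~\ref{scale}~iii), for any forms $\beta$ on $V_i$ and $\lambda$ on $Y_i$,
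\begin{equation}\label{slab}
\|\mathbf 1_{\{\sigma_i\le\rho\}}\,S_T\beta\wedge\lambda\|_p\le C(\rho/T)^{1/p}\|\beta\|_p\|\lambda\|_p .
\end{equation}

\begin{lem}\label{isom}
We have $*^{-1}J'*S_T\approx J'S_T$ and $S_TJ'^*J'S_T\approx S_T^2$.
\end{lem}

\begin{proof}
We may take $T$ large. Put $\rho=\sqrt T$ and $O_i=\{\dist(\cdot,V_i)<\rho<\sigma_i\}\subset C_i$. These subsets of $V$ are pairwise disjoint: if $j\not\le i$, then $\dist(\cdot,V_j)\ge\sigma_i>\rho$ on $O_i$. Let $O\subset\bigsqcup_{i\neq\infty}X_i$ be the union of their preimages. The maps $\psi_i$ identify $O/G$ with an open subset of $X$, and the two metrics differ there by $O(\rho^{-\tau})$. Our normalization of the measures is the one that corresponds to this identification. So the operator $J_\rho=\Sigma\mathbf 1_O\iota$ satisfies
$$*^{-1}J_\rho*\approx J_\rho,\qquad J_\rho^*J_\rho\approx\iota^*\mathbf 1_O\iota .$$
By \eqref{slab} and the last bound of Lemma~\ref{fibre}, we have $(1-\mathbf 1_O)\iota S_T\approx0$, and hence $J_\rho S_T\approx J'S_T$. Since $\iota^*\iota=1$ and $S_T$ commutes with $*$, the lemma follows.
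\end{proof}

\subsection{A homotopy formula}
Let $U:\cM'\to\Omega(X)$ have degree $0$, be bounded on the spaces $L^p$ and commute with $d$. Then $U^\star=*^{-1}U*$ commutes with $\delta$, so its adjoint $U^t=(U^\star)^*$ commutes with $d$. We now modify $\Phi'$ by a homotopy so as to obtain an operator $U$ with $U\approx U^\star$.

Let $\Psi=(\Psi',\Psi_\infty)$ be a homotopy inverse of $\Phi$, and put $F=\Phi\Psi_\infty$. This operator has finite rank, and its image consists of closed forms with compact support. Since $d$ vanishes on the summand $\cZ_\infty$, we have $\Psi_\infty d=0$, and $\Psi_\infty\Phi c=c$ for $c\in\cZ_\infty$. As $\Phi c-\Pi\Phi c$ is an $L^2$ limit of exact forms, it follows that
\begin{equation}\label{FPF}
F\Pi F=F.
\end{equation}

\begin{prop}\label{homotopy}
There are operators $U=U_T:\cM'\to\Omega(X)$ commuting with $d$, and operators $K_T$ with $\|K_T\|_p\le CT$ for $p\in[p_1,p_1']$, such that
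\begin{equation}\label{formula}
U\approx U^\star\approx J'S_T,\qquad 1\approx UU^t+F+[d,K_T].
\end{equation}
Here the commutators are taken on $\{\alpha\in L^p,\ d\alpha\in L^p\}$, a space which all the operators preserve.
\end{prop}

\begin{proof}
Put $L=T^{1/(2p_1')}$. On $\cM'$ define
$$J_0=\Sigma\chi\iota_0,\qquad\Lambda(\beta\otimes c)=(-1)^{\deg\beta}\,\Sigma\big(\chi\,\beta\wedge\lambda_L(c)\big),$$
$$U=\big(\Phi'+[d,\Theta J_0+\Lambda]\big)S_T .$$
The controlled operator $\Phi'-RJ_0R=R\Sigma(1-\chi)\iota_0R$ depends only on the restriction of its argument to the sets $\{\sigma_i\le C\}\subset V_i$. Lemma~\ref{scale} therefore gives $\Phi'S_T\approx RJ_0RS_T\approx RJ_0S_T$. Next,
$$RJ_0+[d,\Theta J_0]=J_0-\Theta\Sigma(d\chi\wedge\iota_0),$$
$$[d,\Lambda](\beta\otimes c)=\Sigma\big(\chi\,\beta\wedge d\lambda_L(c)\big)\pm\Sigma\big(d\chi\wedge\beta\wedge\lambda_L(c)\big).$$
After composition with $S_T$, the terms containing $d\chi$ are $O(LT^{-1/p})$ by \eqref{slab}. The remaining operator is $\beta\otimes c\mapsto\Sigma\big(\chi\,S_T\beta\wedge(c+d\lambda_L(c))\big)$. Lemma~\ref{fibre} now gives $U\approx J'S_T$, and Lemma~\ref{isom} gives
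$$U^\star\approx U,\qquad U^t\approx S_TJ'^*,\qquad U^tU\approx S_T^2 .$$
Moreover $U^tF\approx0$ by Lemma~\ref{scale}~ii), because the image of $J'^*F$ is finite dimensional and lies in every $L^q$, $1<q<\infty$.

Write $A\sim B$ if $A-B=[d,K_T]$ with $\|K_T\|_p\le CT$. This relation is stable under composition with uniformly bounded operators that commute with $d$. We have $S_T\sim1$, $U\sim\Phi'$ and $\Phi'\Psi'\sim1-F$. Hence
$$1-F\sim US_T^2\Psi'\approx UU^tU\Psi'\sim UU^t(1-F)\approx UU^t .\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{resolvent}}
For $z\in\cS$, put $Q=z(z-D)^{-1}$ on $X$ and $Q_0=z(z-D_0)^{-1}$ on $\cM'$. By Mikhlin's theorem, $Q_0$ and $z^{-1}\delta Q_0$ are uniformly bounded on $L^p$ for $1<p<\infty$. Consider the property
$$(P_p)\qquad\qquad\sup_{z\in\cS}\|Q(z)\|_p<\infty .$$
It holds for $p=2$, and $(P_p)$ is equivalent to $(P_{p'})$ by duality. It implies that $\Pi$ is bounded on $L^p$, since $Q(z)\to\Pi$ strongly in $L^2$ as $z\to0$.

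\begin{prop}\label{square}
There is $s\in(0,1)$, depending only on $X$ and $p_1$, such that for every $p\in[p_1,p_1']$ satisfying $(P_p)$,
$$\|Q^2-J'Q_0^2J'^*-\Pi\|_p\le C_p|z|^s\qquad(z\in\cS).$$
\end{prop}

\begin{proof}
By considering $Q(z)\pm Q(-z)$ we obtain, on $L^p$ and on $L^{p'}$,
$$(z^2-\Delta)^{-1}=O(|z|^{-2}),\qquad d(z^2-\Delta)^{-1},\ \delta(z^2-\Delta)^{-1}=O(|z|^{-1}).$$
The operator $d\delta(z^2-\Delta)^{-1}$ is bounded for $|z|=1$, by (c) and Lemma~\ref{crude}. Its derivative in $z$ is $-2z\,d(z^2-\Delta)^{-1}\delta(z^2-\Delta)^{-1}=O(|z|^{-1})$. So it is $O(\ell)$, where $\ell=1+\log(1/|z|)$, and the same holds with $\delta d$ in place of $d\delta$. Since $Q=z(z+D)(z^2-\Delta)^{-1}$, we obtain
\begin{equation}\label{dQ}
dQ,\ Qd,\ Q\delta=O(|z|\ell).
\end{equation}

Take $T=|z|^{-1/2}$. In the rest of this proof, $\approx$ means equality up to $O(|z|^s)$ on $L^p$ and on $L^{p'}$. The exponents $s$ that occur depend only on those in \eqref{formula}, and not on $p$.

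\emph{Step 1: $QU\approx UQ_0$ and $U^tQ\approx Q_0U^t$.} Let $N=U-U^\star\approx0$. Since $U$ commutes with $d$ and $U^\star$ with $\delta$, we have $DU-UD_0=\delta N-N\delta$, as operators from the $L^2$ domain of $D_0$ to the dual of the domain of $D$. Therefore
$$QU-UQ_0=z^{-1}Q(\delta N-N\delta)Q_0\approx0$$
by \eqref{dQ}. The second relation follows by taking adjoints at $\bar z$, since $U^t\approx U^*$.

\emph{Step 2: $U^t\Pi\approx0$ and $\Pi U\approx0$.} For $h\in\cH(X)$, the form $U^th$ is closed and $U^*h$ is coclosed. The complex $\cM'$ has no nonzero $L^2$ harmonic form. So if $P_0$ is the orthogonal projector onto the closed forms of $\cM'$, then $U^t\Pi=P_0(U^t-U^*)\Pi$. The Euclidean projector $P_0$ is bounded on $L^p$ and $L^{p'}$, which gives the first relation. The second follows by taking adjoints.

\emph{Step 3.} Multiply the last relation in \eqref{formula} on each side by $Q$ or by $\Pi$. By \eqref{dQ}, the terms containing $K_T$ are $O(T|z|\ell)\approx0$. Using Step 2 and $Q\Pi=\Pi Q=\Pi$, we find
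$$Q^2\approx QUU^tQ+QFQ,\qquad\Pi\approx QF\Pi,\qquad\Pi\approx\Pi FQ .$$
By \eqref{FPF}, $QFQ=(QF\Pi)(\Pi FQ)\approx\Pi$. By Step 1,
$$QUU^tQ\approx UQ_0^2U^t\approx J'S_TQ_0^2S_TJ'^*.$$
Finally $(1-S_T)Q_0=O(T|z|)\approx0$ by \eqref{ST}.
\end{proof}

We now extend the range of $p$ in steps of controlled size. Put $E(z)=Q^2-J'Q_0^2J'^*$, and suppose that $(P_p)$ holds for some $p\in(p_1,2]$. Proposition~\ref{square} and Lemma~\ref{crude} give
$$\|E(z)-E(z/2)\|_p\le C|z|^s,\qquad\|E(z)-E(z/2)\|_{p_1}\le C|z|^{-2m}.$$
Let $\eta=s/(2s+4m)$, and define $q$ by $1/q=(1-\eta)/p+\eta/p_1$. By the Riesz--Thorin theorem, $\|E(z)-E(z/2)\|_q\le C|z|^{s/2}$. Summing over dyadic scales shows that $E$, and hence $Q^2$, is uniformly bounded on $L^q$. Integrating $\partial_z(z-D)^{-1}=-z^{-2}Q^2$ along rays from the unit circle then gives $(P_q)$.

The number $\eta$ does not depend on $p$. Starting from $p=2$, we thus obtain $(P_p)$ along a sequence of exponents tending to $p_1$. Since $p_1$ was arbitrary, interpolation and duality give $(P_p)$ for all $1<p<\infty$.

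In particular $\cH(X)=\Pi(C_0^\infty)\subset L^p$, and $J$ is bounded on $L^p$. By Proposition~\ref{square} and \eqref{split}, the derivative of $(z-D)^{-1}-J(z-D_0)^{-1}J^*$ is $O(|z|^{s-2})$ on $L^p$. One more integration along rays proves the theorem.\qed

\subsection{End of the proof of Theorem~\ref{main}}
The Riesz transform is
$$\operatorname{sgn}D=\frac2\pi\int_0^\infty D(y^2+\Delta)^{-1}dy,$$
where the integral converges strongly in $L^2$. We also have
$$D(b^2+\Delta)^{-1/2}=\frac2\pi\int_b^\infty D(y^2+\Delta)^{-1}\frac{y\,dy}{\sqrt{y^2-b^2}} .$$
The function $1-\mathbf 1_{y>b}\,y(y^2-b^2)^{-1/2}$ is integrable on $[1,\infty)$. So the part $y\ge1$ of the first integral is bounded on $L^p$, by (c) and Lemma~\ref{crude}. For the other part, Theorem~\ref{resolvent} gives
$$\int_r^1D(y^2+\Delta)^{-1}dy=J\Big(\int_r^1D_0(y^2+D_0^2)^{-1}dy\Big)J^*+O\Big(\int_0^1y^{s-1}dy\Big).$$
By Mikhlin's theorem this is bounded on $L^p$ uniformly in $r>0$. Hence $\operatorname{sgn}D$ is bounded on $L^p$.

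The orthogonal projectors $P_d$ and $P_\delta$ onto $\overline{dC_0^\infty}$ and $\overline{\delta C_0^\infty}$ are products of the two homogeneous components of $\operatorname{sgn}D$. They are therefore bounded on $L^p$, and $1=\Pi+P_d+P_\delta$ there. The image of $P_d$ in $L^p$ is closed and contains $dC_0^\infty$. Conversely, for $\varphi\in C_0^\infty$, the forms
$$d\delta(y^2+\Delta)^{-1}\varphi=P_d\big(1-y^2(y^2+\Delta)^{-1}\big)\varphi$$
belong to the $L^p$ closure of $dC_0^\infty$. As $y\to0$ they stay bounded in $L^p$ and tend to $P_d\varphi$ in $L^2$, hence weakly in $L^p$. So the image of $P_d$ is this closure. The same argument applies to $P_\delta$, which proves iii).

Finally, let $\alpha\in L^p$ satisfy $\Delta\alpha=0$. Interior elliptic estimates give $D\alpha\in L^p$. For $\varphi\in C_0^\infty$, the form $u=(y^2+\Delta)^{-1}\varphi$ has $u,Du,\Delta u\in L^{p'}$, so $\langle\alpha,\Delta u\rangle=0$. Thus
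$$\langle\alpha,\varphi\rangle=\langle\alpha,y^2(y^2+\Delta)^{-1}\varphi\rangle\longrightarrow\langle\alpha,\Pi\varphi\rangle\qquad(y\to0),$$
by weak convergence in $L^{p'}$. Hence $\alpha=\Pi\alpha$, which proves ii).\qed

\subsection{Proof of Theorem~\ref{heat}}
Write $e^{-t\Delta}$ as a Cauchy integral of $(\zeta-\Delta)^{-1}$ over the boundary of $\{|\zeta|<1/t\}\cup\{|\arg\zeta|<\pi/4\}$. Theorem~\ref{resolvent} applies where $|\zeta|\le1$. Where $|\zeta|\ge1$, fact (a) applies after multiplication by $e^{-\Delta}$. It follows that $e^{-t\Delta}$ and $\sqrt t\,De^{-t\Delta}$ are bounded from $L^p$ to $L^q$ uniformly in $t\ge1$. Put $\gamma=1/p-1/q$ and $\nu=\nu_k$.

\emph{Upper bound.} By the semigroup property we may assume $2n\gamma<1$. Let $P$ be $P_d$ or $P_\delta$, and put $H_T=e^{-T^2\Delta}P$. Since $FP_d=0$ and $P_\delta F=0$, we have $H_TFH_T=0$. By Theorem~\ref{equiv} and \eqref{ST}, there is an admissible $K$ such that
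$$1=F+\Phi'S_T\Psi'+[d,\ K+\Phi'\Theta_T\Psi'].$$
Multiply this identity on both sides by $H_T$ and restrict it to $k$-forms. Only the summands of $\cM'$ which are nonzero in degree $k$ contribute. By Lemma~\ref{scale}~ii),
$$\|H_T^2\|_{L^p\to L^q}\le C\big(T^{-\nu\gamma}+T^{-1}(1+T^{1-\nu\gamma})\big)\le CT^{-\nu\gamma}.$$
Summing over the two choices of $P$ gives the bound, with $t=2T^2$.

\emph{Lower bound.} The Cauchy integral also gives
$$\|e^{-T^2\Delta}-\Pi-J'e^{-T^2D_0^2}J'^*\|_2\to0.$$
Let $V_i$ realize the minimum $\nu$. As $B_i$ acts freely on a dense open subset of $V_i$, there is a nonzero smooth $\omega\in\cM'$ of degree $k$, with compact support, carried by the orbit of $V_i$. Let $\omega_T$ be obtained by composing its coefficients with $v\mapsto v/T$, and put $\alpha=J'\omega_T$. Then $\|\alpha\|_r\le CT^{\nu/r}$ for $1<r<\infty$.

By \eqref{ST}, $\|(1-S_{\sqrt T})\omega_T\|_2=o(T^{\nu/2})$ and $\|(1-S_{\sqrt T})e^{-T^2D_0^2}\|_2\to0$. Lemma~\ref{isom} at scale $\sqrt T$ now gives, for large $T$,
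$$\langle(e^{-T^2\Delta}-\Pi)\alpha,\alpha\rangle=\langle e^{-T^2D_0^2}\omega_T,\omega_T\rangle+o(T^\nu)\ge cT^\nu .$$
Dividing by $\|\alpha\|_p\|\alpha\|_{q'}\le CT^{\nu+\nu\gamma}$ gives the bound for large $t$. The semigroup property extends it to all $t\geq1$.\qed

\subsection{The limits of Theorem~\ref{main}}\label{limits}
Part i) fails at $p=1$, where the cohomology is $H_c(X)$ by Theorem~\ref{weights}. It fails at $p=\infty$ because of the constant functions.

For two further examples, let $Y=T^*\C P^1$ be the Eguchi--Hanson space and $X=Y\times Y$. The $L^2$ harmonic form $h$ of $Y$ satisfies $|h|\asymp(1+|y|)^{-4}$. So $\cH(X)$ is spanned by $h(y_1)\wedge h(y_2)$, which is not in weak $L^1$. Since $\Pi=1-P_d-P_\delta$ and $P_\delta=*^{-1}P_d*$, the Hodge projectors of $X$ are not of weak type $(1,1)$.

Theorem~\ref{main} also depends on more than the geometry at infinity. The sphere $\C P^1\times\{y_0\}\subset X$ has trivial normal bundle, since this bundle has rank $6$ and $w_2=0$. Let $M$ be obtained by surgery on this sphere, with a metric equal to that of $X$ outside a small neighbourhood of it. Let $c$ be a compactly supported Poincar\'e dual of $\C P^1$ on the first factor. On the second factor, choose:
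\begin{itemize}
\item a $3$-form $\theta=O(|y|^{-3})$, zero near $y_0$, such that $d\theta$ has compact support and integral $1$;
\item a function $u$, zero near $\{y_0\}\cup\supp d\theta$ and equal to $1$ near infinity.
\end{itemize}
The form $\alpha=d(uc)$ on $M$ has compact support. It vanishes in $\bH^3_p(M)$ for $p\ge4$, because $Y$ has an exhausting sequence of cutoff functions whose gradients tend to zero in $L^p$.

On the other hand, $c\wedge d\theta$ is dual to a parallel copy of the sphere, which bounds in $M$. So $c\wedge d\theta=d\beta$ with $\beta$ compactly supported. The form $c\wedge\theta-\beta$ is closed and square integrable, and its pairing with $\alpha$ is $\pm\int_Yc\wedge c\ne0$. Thus $\Pi\alpha$ is a nonzero $L^2$ harmonic form on $M$ which is exact and does not belong to $L^{4/3}$. On a resolution, this behaviour is excluded because Lemma~\ref{lelong} extends the comparison map across the compact part.

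\end{document}
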